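\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Pp}[subsubsection]{Proposition}
\newtheorem{Lm}[subsubsection]{Lemma}
\newtheorem{Cor}[subsubsection]{Corollary}
\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\on}{\operatorname}
\newcommand{\ov}{\overline}
\newcommand{\A}{\mathbb{A}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\SL}{\on{SL}}
\newcommand{\GL}{\on{GL}}
\newcommand{\Sp}{\on{Sp}}
\newcommand{\ev}{\on{ev}}
\newcommand{\pr}{\on{pr}}
\newcommand{\tr}{\on{tr}}
\newcommand{\Tr}{\on{Tr}}
\newcommand{\Nm}{\on{Nm}}
\newcommand{\Res}{\on{Res}}
\newcommand{\Sel}{\on{Sel}}
\newcommand{\Cl}{\on{Cl}}
\newcommand{\ord}{\on{ord}}
\newcommand{\dx}{d^{\times}\!}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Whittaker coefficients of the sextic theta function and $3$-torsion in class groups}
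\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}

\sssec{Motivation} Whittaker models of metaplectic groups are not unique, so Hecke operators do not determine the Whittaker coefficients of a metaplectic form. The twisted Whittaker categories studied in \cite{L} are meant to express the missing information through a quantum group. The local half of this program is well advanced: see \cite{GL}, \cite{Ga}, \cite{CDR} for sheaves and \cite{BP} for functions. This paper concerns the global half, over a number field, for theta functions on the $N$-fold covers of $\SL_2$.

For $\SL_2$ the stalks of the complex $\mathbb{F}(\mathcal{F}_\emptyset)$ of (\cite{L}, Section~4.3) are Gauss sums of order $N$. The coefficients of the theta function are residues of Dirichlet series built from such sums, and the quantum group suggests what they should be. For $N=6$ it governs the Jones polynomial at a sixth root of unity. The squared absolute value of that invariant is the order of the homology modulo $3$ of the double cover branched along the link \cite{LM}. If primes behave like knots, the sextic coefficient at $m$ should therefore measure the $3$-torsion in the class group of the extension generated by $\sqrt m$. We prove that it does. The analogy is not used in the proofs, which are automorphic.

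\sssec{Kubota's problem} Kubota \cite{Ku} constructed the theta functions and asked for their coefficients. For $N=3$ Patterson \cite{P} showed that they are cubic Gauss sums. For $N\ge 4$ the Hecke relations of \cite{KP} leave the coefficients at squarefree indices undetermined. A conjecture for $N=4$ is found in \cite{EP}.

For $N=6$, Chinta, Friedberg and Hoffstein \cite{CFH} proposed a formula for the coefficients at squares. Wellhausen \cite{We} and Br\"oker and Hoffstein \cite{BH} studied the coefficients at primes numerically. Friedberg and Ginzburg \cite{FG1} obtained forms on the sextic cover by descent from the cubic cover of $\Sp_4$. They computed coefficients of these forms at squares of primes and showed that their projection to the theta representation is nonzero. As far as we know, no formula for the sextic coefficients at general squarefree indices has been proved over a number field.

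\sssec{Main results} Let $K=\QQ(\sqrt{-3})$ and $S_0=\{\infty,2,\sqrt{-3}\}$. Call $m\in K^\times$ \emph{admissible} if it is not a square and $\ord_v m\in\{0,1\}$ for $v\notin S_0$. Every quadratic extension of $K$ is $K(\sqrt m)$ for such an $m$. Write $\mathbf{N}(m)$ for the norm of the part of $m$ prime to $6$, and set
$$
h_3(m)=\#\Cl(K(\sqrt m))[3].
$$
Kubota's series $D_m(\eta,s)$ is the sum, over $c$ prime to $6$, of the terms $g_6(m,c)\mathbf{N}(c)^{-1-s}$, where $g_6$ is the sextic Gauss sum. The terms are weighted by a function of $c$ modulo local sixth powers at $S_0$. The weight depends linearly on a vector $\eta$ in a space $V_{S_0}$ of dimension $27$ (see Section~\ref{global}). The coefficients of the sextic theta functions are
$$
\tau(m,\eta)=\mathbf{N}(m)^{1/12}\Res_{s=1/6}D_m(\eta,s).
$$

\begin{Thm}\label{A}
Let $\eta_1,\dots,\eta_{27}$ be a base of $V_{S_0}$. There is $C>0$ such that for every admissible $m$
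$$
C^{-1}h_3(m)\le\sum_j|\tau(m,\eta_j)|^2\le C\,h_3(m).
$$
For each fixed $\eta$ the ratio $|\tau(m,\eta)|^2/h_3(m)$ takes only finitely many values.
\end{Thm}

This is deduced from an exact formula, Theorem~\ref{exact}. It expresses $\tau(m,\eta)$, up to a factor of absolute value one independent of $\eta$, through the $3$-Selmer group of $K(\sqrt m)$ and explicit local data. We do not determine that factor, and we do not treat square $m$.

\begin{Cor}\label{B}
i) The Ramanujan bound $\tau(m,\eta)\ll_{\eta,\epsilon}\mathbf{N}(m)^\epsilon$ for admissible $m$ is equivalent to the bound $\#\Cl(L)[3]\ll_\epsilon|\on{disc}L|^\epsilon$ for all quadratic extensions $L/K$.\\
ii) For squarefree rational integers $m\ne1,-3$ one has
$$
\max_j|\tau(m,\eta_j)|\asymp\#\Cl(\QQ(\sqrt m))[3].
$$
In particular, $\tau(m,\eta)\ll\mathbf{N}(m)^{1/6+\epsilon}$ for these $m$, whereas convexity gives the exponent $1/4$.
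\end{Cor}

\sssec{Other results and methods} In Part~1 we compute the absolute value of a cubic theta coefficient over any number field containing $\mu_3$. The method is Patterson's \cite{P}. We then solve a local problem for quadratic extensions.

In Part~2 we combine the descent of \cite{FG1} with anisotropic Bessel coefficients. This shows that the sextic coefficients at the indices $mn^2$ come from one automorphic form on a cubic cover of the norm one torus of $L=K(\sqrt m)$ (Proposition~\ref{descent}). Their Dirichlet series in $n$ is then a cubic Kubota series over $L$, which is an analog for quadratic fields of the conjecture of \cite{CFH}. To find the form on the torus, we unfold the integral of a product of quadratic, cubic and sextic theta functions in two ways. Each unfolding is an integral of Shimura's type \cite{Sh}. The deepest external input is Flicker's multiplicity one theorem \cite{Fl}.

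\sssec{Notation} For a nonarchimedean local field write $\cO$, $\varpi$, $q$ for its integers, a uniformizer and the order of its residue field. An additive character $\psi$ gives the characters $\psi_b(x)=\psi(bx)$, a self-dual measure $dx$, and $\dx x=dx/|x|$. For $K$ we take the standard $\psi$, which is unramified outside $3$. The adeles of $K$ are $\A$, and $\chi_m$ is the character of $K(\sqrt m)/K$. For a number field $F$ and a finite set of places $S$ put
$$
A_F^S=\Res_{s=1}\zeta_F^S(s)\,/\,\zeta_F^S(2).
$$
The sign $\doteq$ means equality up to a factor of absolute value one that does not depend on the test vectors.

\sssec{Heisenberg representations}\label{heis} Let $F\supset\mu_3$ be a local field and $(a,b)\in\mathbb{C}^\times$ its cubic Hilbert symbol. It is a symplectic form on $F^\times/F^{\times3}$. Let $V$ be the irreducible unitary projective representation of this group with $\pi(a)\pi(b)=(a,b)\pi(ab)$. Note that $-1$ is a cube. The operator $P=(\dim V)^{-1}\sum_a\pi(a)$ is a unitary involution, and
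\begin{equation}\label{parity}
P\pi(a)P=\pi(a^{-1}),\qquad \tr(P\pi(a))=1 .
\end{equation}
Call a vector \emph{even} if $P$ fixes it. If the residue characteristic is not $3$, then $V$ has an orthonormal base $\pi(\varpi^j)e$, $j\in\mathbb{Z}/3$, where $e$ is even and fixed by $\cO^\times$. For $F=\mathbb{C}$ the space $V$ is a line.

Let $F\supset\mu_3$ be a number field and $V=\otimes'_vV_v$. We view $V_S=\otimes_{v\in S}V_v$ inside $V$ using the vectors $e$. By class field theory, $F^\times/F^{\times3}$ is its own annihilator in $\A_F^\times/\A_F^{\times3}$. Hence $V$ has a unique $F^\times$-invariant functional $\ev$ up to a scalar. Its matrix coefficients $\ev(\pi(a)\eta)$ are all the smooth genuine automorphic functions invariant under cubes. We normalize it by
\begin{equation}\label{ev}
\ev(\eta)\ov{\ev(\eta')}=\sum_{x\in F^\times/F^{\times3}}\ip{\pi(x)\eta}{\eta'} .
\end{equation}
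The sum is finite. By (\ref{parity}) one has $\ev\circ P=\ev$, and $\ev\neq0$ on $V_S$ if $S$ contains the places over $3$. The mean value of $\ev(\pi(a)\eta)\ov{\ev(\pi(a)\eta')}$ over the idele classes $a$ is $\ip{\eta}{\eta'}$.

\part{Cubic theta functions}

\section{Theta representations}

\ssec{} Let $F\supset\mu_3$ be local and $N\in\{3,6\}$. For $N=3$ we use the cubic cover of $\SL_2(F)$. Its Steinberg elements $n(x),w,h(a)$ satisfy $h(a)h(b)=(a,b)h(ab)$. For $N=6$ we use its fibre product with the double cover. The Weil representation is given by
$$
\omega(n(x))\Phi(y)=\psi(xy^2)\Phi(y),\qquad \omega(h(a))\Phi(y)=\lambda(a)|a|^{1/2}\Phi(ay).
$$
For $N=3$ read $\lambda=1$ in what follows. Let $I_N(s)$ be the space of smooth genuine $V$-valued functions with
$$
f(n(x)h(a)g)=\lambda(a)|a|^{1+s}\pi(a)f(g).
$$
Put $J_bf=\int f(wn(x))\psi(-bx)dx\in V$ and $Mf(g)=P\int f(wn(x)g)dx$. Then
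\begin{equation}\label{trans}
J_b(h(a)f)=\lambda(a)|a|^{1-s}\pi(a^{-1})J_{ba^2}f .
\end{equation}

The following facts are standard \cite{KP}. The image $\theta_N\subset I_N(-1/N)$ of $I_N(1/N)$ under $M$ is irreducible. For nonarchimedean $F$, the map $J_b$ identifies the $\psi_b$-twisted Jacquet module of $I_N(s)$ with $V$. By exactness, every $\psi_b$-Whittaker functional on $\theta_N$ factors through $J_b$.

\ssec{} Let $N=3$. The Bruhat decomposition of $wn(x)w$ gives $J_1M=\Gamma(s)J_1$, where
\begin{equation}\label{Gamma}
\Gamma(s)=P\int_{F^\times}\psi(x)|x|^s\pi(x)\,\dx x .
\end{equation}
This integral and similar ones below are principal values, that is, linear combinations of Tate's gamma factors. The operator $\Gamma=\Gamma(1/3)$ is Hermitian and nonzero.

Conjugation by $\on{diag}(a,1)$ lifts to an automorphism $g\mapsto g^a$ of the cover, with
$$
n(x)^a=n(x/a),\qquad h(t)^a=(t,a)h(t),\qquad w^a=h(a^{-1})w.
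$$
Define an operator on $I_3(s)$ by $(d(a)f)(g)=|a|^{(1+s)/2}\pi(a^{-1})f(g^a)$. These formulas give $d(a)d(b)=(a,b)d(ab)$, $d(a^2)=h(a)$, $wd(a)=d(a^{-1})w$, $Md(a)=d(a)M$, and
\begin{equation}\label{dtrans}
J_b(d(a)f)=|a|^{(1-s)/2}\pi(a)J_{ab}f .
\end{equation}

\ssec{} Assume that $F$ is nonarchimedean, $|N|=1$ and $\psi$ is unramified. Let $f_0$ be the spherical vector with $f_0(1)=e$. It generates $\theta_N$ at $s=-1/N$, and
$$
Mf_0=\zeta_v(Ns)\zeta_v(Ns+1)^{-1}f_0.
$$
For $|x|>1$ one has $f_0(wn(x))=|x|^{-1-s}c(x)\pi(x^{-1})e$. Here $c=1$ for $N=3$, and $c(x)=|x|^{1/2}\int_\cO\psi(xy^2)dy$ for $N=6$.

Let $\nu(u)=(\varpi,u)$ and $\rho(u)$ be the cubic and quadratic characters of the residue field $k$. For a unit $b$ put
$$
g=q^{-1/2}\sum_{u\in k^\times}\psi(u/\varpi)\nu(u),\qquad
g_j(b)=q^{-1/2}\sum_{u\in k^\times}\psi(-bu/\varpi)\nu(u)^jc(u/\varpi^j).
$$
Integrating over the sets $|x|=q^j$ gives, for $i\ge0$,
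\begin{equation}\label{sph}
J_{b\varpi^i}f_0=\Big(1+(1-q^{-1})\sum_{\substack{0<j\le i\\ N\mid j}}q^{-js}\Big)e+q^{-(i+1)s-1/2}g_{i+1}(b)\pi(\varpi^{i+1})e .
\end{equation}
The number $g_j$ depends on $j$ modulo $N$. One has $g_N=-q^{-1/2}$, while $|g_j|=1$ and $g_{N-j}=\bar g_j$ for $0<j<N$. For $N=3$ one has $g_1(b)=\nu(b)^{-1}g$. For $N=6$,
\begin{equation}\label{HD}
g_3(b)=\rho(b),\qquad g_5(b)=\rho(b)\nu(4b)g^2 .
\end{equation}
The last equality is the Hasse--Davenport formula $G(\chi)G(\chi\rho)=\chi(4)^{-1}G(\chi^2)G(\rho)$ for the Gauss sums $G$ of $k$, applied to $\chi=\nu^{-1}$.

\begin{Lm}\label{hecke}
Let $b$ be a unit and $W$ a $\psi_b$-Whittaker functional on $\theta_N$, with values in any vector space. Let $i\ge0$.\\
i) For $N=3$ one has $W(d(\varpi^i)f_0)=q^{-i/2}t_iW(f_0)$, where $t_0=1$, $t_1=\ov{g_1(b)}$, $t_2=0$ and $t_{i+3}=q^{1/2}t_i$.\\
ii) For $N=6$ write $W(h(\varpi^i)f_0)=\lambda(\varpi^i)q^{-i}r_i$. Then $r_{i+3}=q^{1/2}r_i$ and $r_2=g_5(b)r_0$. If $b$ is not a square then $r_1=0$.
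\end{Lm}
\begin{proof}
It suffices to treat $W=J_b$ at $s=-1/N$. There the right hand side of (\ref{sph}) is multiplied by $q$ when $i$ increases by $N$. For $0\le i<N$ it equals
$$
e+q^{(i+1)/N-1/2}g_{i+1}(b)\pi(\varpi^{i+1})e.
$$
Now apply (\ref{dtrans}) for i), and (\ref{trans}) for ii).
\end{proof}

\ssec{}\label{global} Let $F\supset\mu_3$ be a number field and $\psi$ a nontrivial character of $\A_F/F$. Let $S$ contain the archimedean places, those dividing $N$, and those where $\psi$ ramifies. For $f\in I_N(s)=\otimes'_v I_{N,v}(s)$ form the Eisenstein series $E(f)(g)=\sum_\gamma\ev f(\gamma g)$. Its residue at $s=1/N$ is denoted $\theta(f)$. It depends only on $\otimes_v M f_v$, normalized at the unramified places. These residues form a square integrable representation $\theta_N\simeq\otimes'_v\theta_{N,v}$.

For $b\in F^\times$ integral outside $S$ and $\eta\in V_S$ set
$$
D_b(\eta,s)=\ev\Big(\eta\otimes\bigotimes_{v\notin S}J_bf_{0,v}\Big),\qquad R_b(\eta)=\Res_{s=1/N}D_b(\eta,s).
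$$
Expanding the product by (\ref{sph}) gives Kubota's series of Gauss sums. If $f$ is spherical outside $S$, the $\psi_b$-coefficient of $E(f)$ at $1$ is $D_b(J_bf_S,s)$. So $D_b$ continues meromorphically, and the $\psi_b$-coefficient of $\theta(f)$ is $R_b(J_bf_S)$.

\section{The size of a cubic coefficient}

\ssec{} Keep the setting of Section~\ref{global}, with $N=3$. Write $R=R_1$ and $\Gamma_S=\otimes_{v\in S}\Gamma_v$.

\begin{Pp}\label{norm}
For $\xi,\eta\in V_S$ one has
$$
R(\xi)\ov{R(\eta)}=\tfrac13(A_F^S)^2\ip{\Gamma_S\xi}{\eta}.
$$
In particular, $\Gamma_S$ is positive of rank one, and every $\Gamma_v$ has rank one.
\end{Pp}
\begin{proof}
Let $\Psi:F_S^\times\to V_S$ be smooth with compact support. By (\ref{dtrans}) there is $f\in I_3(1/3)$, spherical outside $S$, with $J_1(d(a)f_S)=\Psi(a)$. Let $\Lambda(f)$ and $\Lambda_0(f)$ be the values at $1$ of $\theta(f)$ and of its constant term. For $a\in F^\times$ one has $\theta(d(a)f)(g)=\theta(f)(g^a)$. So we may form
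$$
Z(z)=\int_{F^\times\backslash\A_F^\times}(\Lambda-\Lambda_0)(d(a)f)\;\ov{\ev(\pi(a)\eta)}\;|a|^z\,\dx a ,
$$
where $\cO_v^\times$ has volume one for $v\notin S$.

Insert the Fourier expansion and use Lemma~\ref{hecke}~i). For $\on{Re}z\gg0$ this gives
$$
Z(z)=\zeta_F^S(3z+1)\int_{F_S^\times}R(\Psi(a))\,\ov{D_1(\pi(a)\eta,\bar z)}\,|a|^z\,\dx a .
$$
The residue at $z=1/3$ is therefore
$$
\zeta_F^S(2)\int_{F_S^\times} R(\Psi(a))\,\ov{R(\pi(a)\eta)}\,|a|^{1/3}\,\dx a.
$$

On the other hand, $\Lambda(d(a)f)=\Lambda(d(a^{-1})wf)$. As $|a|\to0$, this differs by a rapidly decreasing function from
$$
\Lambda_0(d(a^{-1})wf)=\tfrac13A_F^S\,|a|^{-1/3}\ev\big(\pi(a)(Mf_S)(w)\big).
$$
The idele classes of norm one have volume $\Res_{s=1}\zeta_F^S$. So the same residue equals
$$
\tfrac13A_F^S\,\Res_{s=1}\zeta_F^S(s)\;\ip{(Mf_S)(w)}{\eta}.
$$
By Fourier inversion and (\ref{dtrans}),
$$
(Mf_S)(w)=\int_{F_S}J_a(Mf_S)\,da=\int_{F_S^\times}|a|^{1/3}\pi(a)^{-1}\Gamma_S\Psi(a)\,\dx a .
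$$
Since $\Psi$ is arbitrary, the claim follows.
\end{proof}

\sssec{}\label{unry} At an unramified place put $y_v=e+q^{-1/6}g\pi(\varpi)e$. This is the value of $J_1f_0$ at $s=-1/3$. For $f_0\in I_3(1/3)$ one has $\Gamma_vJ_1f_0=(1+q^{-1})y_v$ and $\ip{J_1f_0}{y_v}=1+q^{-1}$. Hence $\Gamma_v=\ip{\cdot}{y_v}y_v$.

\section{Local problem: quadratic extensions}

\ssec{} From now on $m\in K^\times$ is not a square, $L=K(\sqrt m)$, and $S\supset S_0$ is finite. Let $T$ be the torus of elements of norm one in $L$. Locally and globally, $L^\times$ modulo cubes is the orthogonal sum of $T$ and $K^\times$ modulo cubes. These summands are the eigenspaces of the Galois involution.

So Section~\ref{heis} applies to $T$ with the symbol of $L$. It gives $V^T$, $\pi_T$, $P_T$ and $\ev_T$. Write $V$ for the representation attached to $K$, and $\bar V$ for its complex conjugate. Then
\begin{equation}\label{split}
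V^L=V^T\otimes\bar V,\qquad \pi_L(x)=\pi_T(\bar x/x)\otimes\bar\pi(\Nm x),\qquad \ev_L=\ev_T\otimes\ov{\ev}.
\end{equation}
If $v\nmid3$ does not split in $L$, then $T(K_v)$ is $3$-divisible and $V_v^T$ is a line. Let $V_S^{T,+}\subset V^T_S$ be the subspace of vectors even at each $v\in S$.

Equip $L$ with the character $\psi_L(x)=\psi(\Tr(x/2\sqrt m))$. It is unramified over every $v\nmid6$ with $\ord_vm\in\{0,1\}$. Let $\Gamma_S^L$ be the operator on $V_S^L$ attached to $\psi_L$. By Proposition~\ref{norm} and Section~\ref{unry}, there is $y=\otimes_{v\in S} y_v$ with $\Gamma_S^L=\ip{\cdot}{y}y$. Define a linear map $V_S\to V_S^T$, $\eta\mapsto y[\eta]$, by
$$
\ip{y[\eta]}{\xi}=\ip{y}{\xi\otimes\ov{P\eta}}\qquad(\xi\in V^T_S).
$$

\begin{Pp}\label{inj}
If $\xi\in V_S^{T,+}$ and $\ip{\xi\otimes\bar\eta}{y}=0$ for all $\eta\in V_S$, then $\xi=0$. The image of $\eta\mapsto y[\eta]$ is $V_S^{T,+}$.
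\end{Pp}
\begin{proof}
We may work at one finite place. Take the partial trace of (\ref{Gamma}) over $\bar V$, using (\ref{parity}) and (\ref{split}), and integrate first along $K_v^\times\subset L_v^\times$. The result is a nonzero multiple of $P_TQ$, where
$$
Q=\int_{T(K_v)}|t+t^{-1}-2|_v^{-1/3}\,\pi_T(t)\,dt .
$$
For the first claim it suffices to show that $Q$ is positive definite on even vectors.

Let $\bar T=T(K_v)/T(K_v)^3$. Consider the chain of subgroups $H\subset\bar T$ formed by $\bar T$ and the images of the higher unit groups, including the full group of units. The annihilator under the Hilbert symbol of a step of the unit filtration is again such a step, or the whole group. So each $H$ in the chain satisfies $H\subset H^\perp$ or $H^\perp\subset H$. Put $Q_H=\sum_{x\in H}\pi_T(x)$. In the first case $Q_H$ is a positive multiple of an orthogonal projector. In the second case the definition of $P_T$ shows that $Q_H$ is a positive multiple of $P_TQ_{H^\perp}$. In both cases $Q_H\ge0$ on even vectors.

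We claim that $Q$ is a combination of the $Q_H$ with nonnegative coefficients, in which $Q_{\{1\}}=1$ occurs. If $v$ is not split, the weight in $Q$ is an unbounded increasing function of the valuation of $t-1$, and the claim is clear. If $v$ is split, the same holds on units, where the weight is at least $1$. At valuation $j\ne0$ the weight is $q^{-|j|/3}$. After summing over $j$ in a class modulo $3$, the total weight is
$$
\frac{q^{-1/3}+q^{-2/3}}{1-q^{-1}}\ \text{ for } j\equiv\pm1,\qquad\text{and at least }\ \frac{1+q^{-1}}{1-q^{-1}}\ \text{ for } j\equiv0.
$$
The second number is the larger one, which proves the claim.

Finally, $\psi_L(\bar x)=\psi_L(-x)$, so $\Gamma^L_v$ commutes with $P_T\otimes1$. Thus $y_v$ is an eigenvector of $P_T\otimes 1$, and it is even by the first claim. The second claim follows.
\end{proof}

\ssec{} Define a linear form $\ell$ on $V_S\otimes\bar V_S$ by
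\begin{equation}\label{ell}
\ell(\eta\otimes\bar\eta')=\iint_{(K_S^\times)^2}\psi(2mx+mz)\chi_m(x)|xz|^{1/3}\ip{\pi(xz)^{-1}\eta}{\eta'}\,\dx x\,\dx z .
\end{equation}

\begin{Lm}\label{weil}
If $m$ is a unit outside $S$, then $\ell(\eta\otimes\bar\eta')\doteq\ip{y[\eta]\otimes\bar\eta'}{y}$.
\end{Lm}
\begin{proof}
The right hand side is $\ip{\Gamma'\bar\eta'}{\ov{P\eta}}$, where $\Gamma'$ is the partial trace of $\Gamma_S^L$ over $V_S^T$. Substitute $x\mapsto2\sqrt m\,x$ in (\ref{Gamma}). Since $|2|_S=|m|_S=1$, we get
$$
\Gamma'=P\int_{L_S^\times}\psi(\Tr x)\,|\Nm x|^{1/3}\,\bar\pi(4m\Nm x)\,\dx x .
$$
For a character $\chi$ of $K_v^\times$ one has $\gamma(s,\chi\circ\Nm,\psi\circ\Tr)\doteq\gamma(s,\chi,\psi)\gamma(s,\chi\chi_m,\psi)$, with a constant independent of $\chi$ (\cite{JL}, Sections~1 and~4). Expanding $\bar\pi$ in cubic characters gives
$$
\ip{\Gamma'\bar\eta'}{\ov{P\eta}}\doteq\iint\psi(x+z)\chi_m(x)|xz|^{1/3}\ip{\pi(4mxz)^{-1}\eta}{\eta'}\,\dx x\,\dx z .
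$$
Replace $x$ by $2mx$ and $z$ by $mz$. Since $8m^3$ is a cube, we obtain (\ref{ell}).
\end{proof}

\begin{Lm}\label{ram}
Let $v\nmid6$, $\ord_vm=1$, and let $f_0\in I_6(1/6)$ be spherical. Take $y_v$ as in Section~\ref{unry}. Then $y_v[J_mf_0]=1+q^{-1}$.
\end{Lm}
\begin{proof}
Use the uniformizers $m$ of $K_v$ and $\sqrt m$ of $L_v$. For $u\in\cO_v^\times$ one has $\psi_L(u/\sqrt m)=\psi(u/m)$ and $(\sqrt m,u)_L=(m,u)$. So both fields have the same Gauss sum $g$, and $y_v=e+q^{-1/6}g\,\bar\pi(m)e$. By (\ref{sph}), $J_mf_0=e+q^{-5/6}\bar g\,\pi(m^2)e$. Hence $\ov{PJ_mf_0}=e+q^{-5/6}g\,\bar\pi(m)e$.
\end{proof}

\part{The sextic theta function}

\section{Descent from $\Sp_4$}

\ssec{} In this section $m$ is a unit outside $S$. Write $W_m$ for the $\psi_m$-Fourier coefficient. For $v\notin S$ define vectors $r_i=r_{i,v}\in V_v^T$ by
$$
r_0=e,\qquad r_2=\rho(m)\nu(4m)g^2e,\qquad r_{i+3}=q^{1/2}r_i,
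$$
$$
r_1=\begin{cases}\nu(2\sqrt m)\,g\,\big(\pi_T(\varpi)+\pi_T(\varpi^{-1})\big)e&\text{if $v$ splits in $L$,}\\ 0&\text{otherwise.}\end{cases}
$$
In the split case $T(K_v)$ is identified with $K_v^\times$. The rest of the section proves the following.

\begin{Pp}\label{descent}
There is a linear map $\xi:V_S\to V_S^{T,+}$ with the following property. Let $f\in I_6(1/6)$ be spherical outside $S$, and let $a=(\varpi_v^{i_v})_{v\notin S}$ with all $i_v\ge0$. Then
\begin{equation}\label{shape}
W_m(\theta(f))(h(a))=\lambda(a)|a|\,\ev_T\Big(\xi(J_mf_S)\otimes\bigotimes_{v\notin S}r_{i_v}\Big).
\end{equation}
\end{Pp}

\ssec{The cubic theta representation} The roots of $\Sp_4$ are $\pm2e_i$ and $\pm e_1\pm e_2$. The simple roots are $\alpha=e_1-e_2$ and $\beta=2e_2$. We use the cubic cover that restricts to the previous one on each long root $\SL_2$. The torus elements $h_1(a)$, $h_2(b)$ of the two long roots commute. We embed $\SL_2$ by the root $2e_1$.

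Let $\Theta\simeq\otimes'\Theta_v$ be the theta representation. It is the residue at $(s_1,s_2)=(2/3,1/3)$ of the Borel Eisenstein series induced from $V\otimes V$. We use the following results (\cite{FG1}, \cite{FG2}, \cite{Gao}).

\begin{itemize}
\item[(a)] $\Theta$ is nonzero. Its Borel constant term, and the Borel Jacquet module of $\Theta_v$ for finite $v\nmid3$, is $V\otimes V$. The element $h_1(a)h_2(b)$ acts by $|a|^{4/3}|b|^{2/3}\pi(a)\otimes\pi(b)$. The Klingen constant term restricts to $V\otimes\theta_3$ on the Levi subgroup.
\item[(b)] For finite $v\nmid3$ the representation $\Theta_v$ has no Whittaker functional. So the nondegenerate Whittaker coefficients of $\Theta$ vanish.
\end{itemize}

Let $U$ be the unipotent radical of the Siegel parabolic. It consists of symmetric matrices $u$, on which the Levi subgroup $\GL_2$ acts by $u\mapsto gu\,{}^tg$. The entries $u_{11},u_{12},u_{22}$ correspond to the roots $2e_1$, $e_1+e_2$, $2e_2$. For $b\in K$ put $\psi^b(u)=\psi(bu_{11}-u_{22})$. Let $B_b(\varphi)$ be the $(U,\psi^b)$-coefficient of $\varphi\in\Theta$ at $1$.

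\ssec{Fourier--Jacobi coefficients}\label{FJ} The root subgroups for $-\alpha$, $\alpha+\beta$, $\beta$ form a Heisenberg group normalized by $\SL_2$. Integrating $\varphi\in\Theta$ over it against the theta series of $\Phi\in\omega$ gives an automorphic function $\mathcal{J}(\varphi,\Phi)$ on the sextic cover. Put $\varphi*\Phi=\int_\A\Phi(y)\,x_{-\alpha}(y)\varphi\,dy$. Unfolding the theta series gives, for all $b\in K$,
\begin{equation}\label{unf}
W_b(\mathcal{J}(\varphi,\Phi))(h(a))=\lambda(a)|a|^{-1/2}B_b\big(h_1(a)(\varphi*\Phi)\big).
\end{equation}

By (b), $B_0$ is invariant under $x_\alpha(\A)$. It is therefore a Whittaker coefficient of the Klingen constant term. By (a), the constant term of $\mathcal{J}(\varphi,\Phi)$ then comes from a section of $I_6(-1/6)$, because $4/3-1/2=1-1/6$.

The same holds locally for $v\notin S$. Let $\sigma_v$ be the coinvariants of $\Theta_v\otimes\omega_v$ under the Heisenberg group. The map $\varphi\otimes\Phi\mapsto\varphi*\Phi$ identifies the $\psi_b$-twisted Jacquet module of $\sigma_v$ with the $(U,\psi^b)$-coinvariants of $\Theta_v$. For $b=0$, (a) and (b) show that this is a multiple of the Jacquet module of $\theta_{6,v}$. A representation generated by a spherical vector has no cuspidal subquotient. So the subrepresentation of $\sigma_v$ generated by the spherical data embeds in a multiple of $I_6(-1/6)$. It is therefore $\theta_{6,v}$, and Lemma~\ref{hecke}~ii) applies to it.

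\ssec{Bessel coefficients} The stabilizer of $\psi^m$ in $\GL_2$ is generated by $T$ and $\iota=h_1(-1)$, which acts on $T$ by inversion. Each $t\in T$ has a unique lift $h_T(t)$ with $\iota h_T(t)\iota^{-1}=h_T(t)^{-1}$. By uniqueness this lift agrees with the rational and the integral splittings. Its cocycle is the square root in $\mu_3$ of the commutator.

The commutator is $(t,t')_L^2$. At split places this follows from the relations for $h_1,h_2$. At nonsplit $v\nmid3$ both sides are trivial. At the only place over $3$ it follows from the product formula and weak approximation. Thus $h_T(t)h_T(t')=(t,t')_L\,h_T(tt')$.

\begin{Lm}\label{bessel}
Let $v\nmid3$ be a finite place split in $L$. The $(U,\psi^m)$-coinvariants of $\Theta_v$ are isomorphic to $V_v^T$, and $\iota$ acts on them by $P_T$. If $v\notin S$, let $\varphi_0$ be the spherical vector. Then the projection $\pr:\Theta_v\to V_v^T$ can be normalized so that $\pr(h_1(\varpi^i)\varphi_0)=q^{-3i/2}r_i$ for all $i\ge0$.
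\end{Lm}
\begin{proof}
\emph{Step 1.} First consider a character $\psi(cu_{12})$ of $U$, with $c$ a unit. Its torus is $h'(t)=h_1(t)h_2(t^{-1})$. Let $\mathcal{W}:\Theta_v\to\mathcal{M}$ be the projection to the coinvariants for the group with roots $\alpha$, $\alpha+\beta$, $2\alpha+\beta$. We take the character that is nontrivial only on $x_\alpha$ and is obtained from $\psi(cu_{12})$ by the reflection $w_\beta$. By root exchange \cite{GRS}, the integral
$$
\pr'(\varphi)=\int_{K_v}\mathcal{W}(w_\beta x_\beta(z)\varphi)\,dz
$$
identifies the coinvariants for $(U,\psi(cu_{12}))$ with $\mathcal{M}$.

By (b), $x_\beta$ acts trivially on $\mathcal{M}$. So $\mathcal{M}$ is the Whittaker module of the Siegel Jacquet module. By (a), the latter is the tensor product of a cubic theta representation of the short root $\SL_2$ with the Heisenberg representation of the scalars $h_1(t)h_2(t)$. By Lemma~\ref{hecke}~i), $\mathcal{M}$ is that Heisenberg representation. The element $h'(t)$ acts on it by $|t|^{-2}h_1(t)h_2(t)$, and cubes act trivially. Hence $\mathcal{M}\simeq V_v^T$.

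Put $m_i=\mathcal{W}(h_1(\varpi^i)\varphi_0)$. Then $m_i=0$ for $i<0$, and Lemma~\ref{hecke}~i) gives $m_0\neq0$ and $m_2=0$. We take $m_0=e$. The action of the scalar units shows that $m_1=q^{-3/2}g'h'(\varpi^{-1})e$ for some number $g'$. The Iwasawa decomposition of $w_\beta x_\beta(z)$ gives $\pr'(\varphi_0)=e$.

\emph{Step 2.} The form $mx_1^2-x_2^2$ equals $-x_1x_2$ in the base $(\pm1/2\sqrt m,\,1/2)$, and $\iota$ exchanges these two vectors. So $(\psi^m,\iota)$ is conjugate to the character of Step~1 with $c=-1$, together with an element fixing $\varphi_0$. Since $\iota$ inverts $T$, it acts by $\pm P_T$. Since it fixes $e$, the sign is $+$. This proves the first claim.

\emph{Step 3.} Let $v\notin S$. The integral element $x_{-\alpha}(\sqrt m)\,x_\alpha(-1/2\sqrt m)$ transforms $\psi^m$ into the character of Step~1 with $c=-2\sqrt m$. For $i\ge0$, conjugation by $h_1(\varpi^i)^{-1}$ keeps $x_{-\alpha}(\sqrt m)$ integral. So
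\begin{align*}
\pr(h_1(\varpi^i)\varphi_0)&=\pr'\big(x_\alpha(1/2\sqrt m)\,h_1(\varpi^i)\varphi_0\big)\\
&=\int\psi(z)\,\mathcal{W}\big(w_\beta x_\beta(z)h_1(\varpi^i)\varphi_0\big)\,dz\\
&=m_i+q^{-3/2}g\,h'(\varpi)m_{i-1}.
\end{align*}
The second equality is the commutation relation for $x_\beta(z)$ and $x_\alpha$. The third is the computation that gave (\ref{sph}).

After multiplication by $q^{3i/2}$, the values for $i=1,2$ are $gh'(\varpi)e+g'h'(\varpi^{-1})e$ and $gg'e$. Write $h'(\varpi)=\kappa\,h_T(\varpi)$ with $\kappa^3=1$. The first value is fixed by $\iota$, hence even, so $g'=\kappa^2g$. By Section~\ref{FJ}, Lemma~\ref{hecke}~ii) and (\ref{HD}), the second value is $\nu(4m)g^2e$. Thus $\kappa^2=\nu(2\sqrt m)^2$, that is, $\kappa=\nu(2\sqrt m)$. This gives $r_1$ and $r_2$. The periodicity follows from Lemma~\ref{hecke}~ii).
\end{proof}

\sssec{} Let $\Sigma$ be the span of the functions $\mathcal{J}(\varphi,\Phi)$ such that $\varphi,\Phi$ are spherical outside $S$ and, at every $v\in S$, the vector $\varphi$ is fixed by $\iota_v$ and $\Phi$ is even. This space is stable under the cover of $\SL_2(K_S)$.

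\begin{Lm}\label{sigma}
For each $F\in\Sigma$, the function $W_m(F)(h(a))$ has the form of the right hand side of (\ref{shape}), with some vector of $V_S^{T,+}$ in place of $\xi(J_mf_S)$.
\end{Lm}
\begin{proof}
For $\varphi\in\Theta$ the function $t\mapsto B_m(h_T(t)\varphi)$ is left invariant under $T(K)$. It is invariant under $T(K_v)^3$ for almost all $v$. At split $v$ this is Lemma~\ref{bessel}, and at inert $v$ the group $T(K_v)$ is integral. By weak approximation the function is invariant under $T(\A)^3$. So it equals $\ev_T(\pi_T(t)\mathbf{B}(\varphi))$ for a unique $\mathbf{B}(\varphi)\in V^T$.

The map $\mathbf{B}$ is equivariant for $T$ and for $(U,\psi^m)$. At split $v\nmid 3$ it factors through $\pr$. At inert $v\notin S$ its values on the vectors $h_1(\varpi^i)\varphi_0$ are given by Section~\ref{FJ} and Lemma~\ref{hecke}~ii). With (\ref{unf}) this proves the formula, the vector being $\mathbf{B}(\varphi*\Phi)\in V_S^T$.

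It remains to check evenness. The vector $\varphi*\Phi$ is fixed by every $\iota_v$. So $\mathbf{B}(\varphi*\Phi)$ is even at each $v\nmid3$: either Lemma~\ref{bessel} applies, or $V_v^T$ is a line. Since $\iota$ is rational, the global operator $P_T$ also fixes $\mathbf{B}(\varphi*\Phi)$. There is only one place over $3$, so the vector is even there as well.
\end{proof}

\ssec{Removing cusp forms} Flicker (\cite{Fl}, Section~5.3) proved that the discrete spectrum of Kubota's $N$-fold cover of $\GL_2(\A)$ is multiplicity free. We need the following consequence.

\begin{Lm}\label{flicker}
No cuspidal representation of the sextic cover of $\SL_2(\A)$ is isomorphic to $\theta_6$.
\end{Lm}
\begin{proof}
Suppose that $\sigma$ is one. The preimage $\tilde Z$ of the scalars commutes with the cover of $\SL_2(\A)$. Choose an irreducible unitary automorphic representation $\tau$ of $\tilde Z$ that agrees with $\theta_6$ on the intersection of the two groups. Then $\theta_6\otimes\tau$ and $\sigma\otimes\tau$ are isomorphic and orthogonal automorphic representations of the product $G^*$ of these groups.

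The rational points of $G^*$ are the matrices with square determinant. Conjugation by $\on{diag}(a,1)$ twists $\lambda$ by $\chi_a$. So the conjugates of $\theta_6$ by $a\in K^\times/K^{\times2}$ are pairwise nonisomorphic. Hence both representations induced from $G^*$ embed in the $L^2$ space of the cover of $\GL_2$. Their images are orthogonal, and the second is cuspidal. This contradicts multiplicity one.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{descent}]
By Section~\ref{FJ}, the constant term of any $F\in\Sigma$ has exponent $5/6<1$. So $F$ is square integrable. At each $v\notin S$ it generates the nontempered representation $\theta_{6,v}$, so it lies in the discrete spectrum. Its residual part has the same constant term, hence lies in $\theta_6$.

This residual part is nonzero for some $F$. Indeed, by (a) and Proposition~\ref{norm}, $B_0$ is nonzero on some $\varphi$ spherical outside $S$. By (a), averaging $\varphi$ over the $\iota_v$ does not change $B_0(\varphi)$. Now take $\Phi_S$ even and concentrated near $0$.

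By Lemma~\ref{flicker}, the $L^2$ closure of $\Sigma$ therefore contains all vectors of $\theta_6$ spherical outside $S$. Convolve with test functions on the cover of $\SL_2(K_S)$ and use the Dixmier--Malliavin theorem. We see that each smooth such vector is a locally uniform limit of elements of $\Sigma$. The functions of $a$ in Lemma~\ref{sigma} form a finite-dimensional space, so the lemma passes to the limit. Finally, the left hand side of (\ref{shape}) depends linearly on $J_mf_S$ alone. So $\xi$ can be chosen linear.
\end{proof}

\section{The triple product}

\ssec{} Let $\Sel_S(m)$ be the group of $x\in L^\times/L^{\times3}$ such that $\bar x=x^{-1}$ and the valuation of $x$ is divisible by $3$ at all places not over $S$. Write $R_m$ for the sextic residue of Section~\ref{global}. Our exact formula is as follows.

\begin{Thm}\label{exact}
Let $S\supset S_0$, and let $m\in K^\times$ be a nonsquare with $\ord_vm\in\{0,1\}$ for $v\notin S$. For $\eta\in V_S$ one has
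$$
R_m(\eta)\doteq\frac{A_K^S}{\sqrt{12}}\,\ev_T(y[\eta]).
$$
Consequently
$$
|R_m(\eta)|^2=\frac{(A_K^S)^2}{12}\sum_{x\in\Sel_S(m)}\ip{\pi_T(x)y[\eta]}{y[\eta]} .
$$
\end{Thm}

The second formula follows from the first and (\ref{ev}). Adding to $S$ a place $v$ dividing $m$ divides $A_K^S$ by $1+q^{-1}$. So by Lemma~\ref{ram} we may and do assume that $m$ is a unit outside $S$. By Proposition~\ref{descent}, it then suffices to show that
\begin{equation}\label{goal}
\xi(\eta)\doteq12^{-1/2}A_K^S\;y[\eta].
\end{equation}

\ssec{The period} Let $\omega_m$ be the Weil representation for $\psi_m$. Its torus character is $\lambda\chi_m$. Let $\vartheta$ be the theta series of a vector $\Phi\in\omega_m$. Take sections $f\in I_6(s')$ and $f'\in\bar I_3(s)$, where $\bar I_3$ is the family of complex conjugate type, with values in $\bar V$. Assume that $f,f',\Phi$ are spherical outside $S$. Assume also that at each $v\in S$ the sections $f_v,f'_v$ have disjoint supports in $\mathbb{P}^1$.

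The product $E(f)\bar\vartheta E(f')$ descends to $G=\SL_2$. The product of the three constant terms is a sum of functions transforming under $h(a^3)$ by $\chi_m(a)$ times a power of $|a|$. Since $\chi_m\ne1$, its integral over each level set of the height is zero. Hence the integral of $E(f)\bar\vartheta E(f')$ over a truncated fundamental domain has a limit. The limit has no poles other than those of the Eisenstein series. Let $\mathcal{P}$ be its double residue at $s'=1/6$, $s=1/3$.

Either Eisenstein series may be unfolded as in \cite{Z}, the constant terms again contributing zero. With $\mathsf{N}=\{n(x)\}$, this gives
\begin{align}
\mathcal{P}&=\Res_{s=1/3}\int_{\mathsf{N}(\A)\backslash G(\A)}W_m(\theta(f))(g)\;\ov{\omega_m(g)\Phi(1)}\;\ov{\ev}f'(g)\,dg\label{first}\\
&=\Res_{s'=1/6}\int_{\mathsf{N}(\A)\backslash G(\A)}W_m(\theta(f'))(g)\;\ov{\omega_m(g)\Phi(1)}\;\ev f(g)\,dg .\label{second}
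\end{align}
The integrals converge for large real part of the parameter. At $s'=1/6$, $s=1/3$ their $S$-parts are the following vectors of $V_S\otimes\bar V_S$:
\begin{align*}
Z&=\int_{G(K_S)}f(wg)\otimes f'(g)\;\ov{\omega_m(g)\Phi(1)}\,dg,\\
Z'&=\int_{G(K_S)}f(g)\otimes f'(wg)\;\ov{\omega_m(g)\Phi(1)}\,dg .
\end{align*}
Here we have inserted the Jacquet integrals of $f$ and $f'$ respectively.

\ssec{First unfolding} Insert (\ref{shape}) into (\ref{first}). The factor at $v\notin S$ is a vector of $V_v^T\otimes\bar V_v=V_v^L$, namely
\begin{multline*}
\sum_{i\ge0}\chi_m(\varpi)^iq^{-i(s+1/2)}\,r_i\otimes\bar\pi(\varpi^i)e\\
=L_v(3s+1,\chi_m)\Big(e+q^{-s-1/2}r_1\otimes\bar\pi(\varpi)e+q^{-2s-1}r_2\otimes\bar\pi(\varpi^2)e\Big).
\end{multline*}
We claim that the vector in parentheses is $J_1f_0$ for the cubic cover over $L_v$ and the character $\psi_L$.

If $v$ splits, (\ref{sph}) shows that this Jacquet integral is
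$$
\big(1+q^{-s-1/2}\nu(2\sqrt m)g\,\pi_L(\varpi,1)\big)\big(1+q^{-s-1/2}\nu(2\sqrt m)g\,\pi_L(1,\varpi)\big)e ,
$$
and the claim follows from (\ref{split}). If $v$ is inert, the Hasse--Davenport lifting formula shows that the Gauss sum of $(L_v,\psi_L)$ is $-\nu(4m)g^2$. The claim follows since $\rho(m)=-1$ and $r_1=0$.

So the integral in (\ref{first}) is $L^S(3s+1,\chi_m)$ times a cubic Kubota series over $L$. Apply Proposition~\ref{norm} to $L$. Since $L^S(2,\chi_m)A_L^S=L^S(1,\chi_m)A_K^S$, we obtain
\begin{equation}\label{P1}
\mathcal{P}\doteq3^{-1/2}L^S(1,\chi_m)\,A_K^S\,\ip{(\xi\otimes1)Z}{y} .
\end{equation}

\ssec{Second unfolding} By Lemma~\ref{hecke}~i) and $h(a)=d(a^2)$, the factor at $v\notin S$ in (\ref{second}) is
\begin{multline*}
\sum_{i\ge0}\bar t_{2i}\,\chi_m(\varpi)^iq^{-i(s'+1/2)}\pi(\varpi^i)e\\
=L_v(3s'+\tfrac12,\chi_m)\Big(e+q^{-2s'-1/2}g_1(m)\pi(\varpi^2)e\Big).
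\end{multline*}
The vector in parentheses is $PJ_mf_0$ for $f_0\in I_3(2s')$. Recall that $\ev\circ P=\ev$. Let $R$ be the cubic residue over $K$ for the character $\psi_m$. The $S$-part of $W_m(\theta(f'))$ is given by $\bar R$. So
$$
\mathcal{P}=\tfrac12L^S(1,\chi_m)\,(RP\otimes\bar R)(Z') .
$$
By Proposition~\ref{norm} and (\ref{Gamma}),
\begin{equation}\label{RR}
(RP\otimes\bar R)(\eta\otimes\bar\eta')=\tfrac13(A_K^S)^2\int_{K_S^\times}\psi(mz)|z|^{1/3}\ip{\pi(z^{-1})\eta}{\eta'}\,\dx z .
\end{equation}

We now compare $Z'$ with $Z$. The formula $\varrho(a)=\pi(a^{-1})\otimes\bar\pi(a)$ defines a linear representation of $K_S^\times$. Integrate first over the diagonal torus, and in $Z'$ replace $g$ by $wg$. Both vectors become integrals over $G(K_S)$ modulo the torus, with compact support, of an operator applied to $f(wg)\otimes f'(g)$. Up to constants of absolute value one, the operators for $Z$ and $Z'$ are
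$$
\int\ov{\omega_m(g)\Phi(a)}\,\chi_m(a)|a|^{2/3}\varrho(a)\,\dx a
$$
and
$$
\int\ov{\omega_m(wg)\Phi(a)}\,\chi_m(a)|a|^{1/3}\varrho(a)^{-1}\,\dx a .
$$
The element $w$ acts by the Fourier transform for $\psi_{2m}$. So Tate's local functional equation gives
$$
Z'\doteq\int_{K_S^\times}\psi(2mx)\chi_m(x)|x|^{1/3}\varrho(x)^{-1}Z\,\dx x .
$$
Substitute this into (\ref{RR}) and use $\pi(x)\pi(z^{-1})\pi(x)=\pi(xz)^{-1}$. The result is the form $\ell$ of (\ref{ell}):
\begin{equation}\label{P2}
\mathcal{P}\doteq\tfrac16L^S(1,\chi_m)\,(A_K^S)^2\,\ell(Z) .
\end{equation}

\sssec{End of the proof of Theorem~\ref{exact}} Choose $f_S$ concentrated near $w$, $f'_S$ near $1$, and $\Phi_S$ near $1$. The resulting vectors $Z$ span $V_S\otimes\bar V_S$. Since $L^S(1,\chi_m)\neq0$, formulas (\ref{P1}), (\ref{P2}) and Lemma~\ref{weil} give
$$
\ip{\xi(\eta)\otimes\bar\eta'}{y}\doteq12^{-1/2}A_K^S\,\ip{y[\eta]\otimes\bar\eta'}{y}
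$$
for all $\eta,\eta'$. Both $\xi(\eta)$ and $y[\eta]$ lie in $V_S^{T,+}$. So Proposition~\ref{inj} yields (\ref{goal}). \qed

\section{Class groups}

\ssec{Proof of Theorem~\ref{A}} Take $S=S_0$, so that $\mathbf{N}(m)=|m|_S$. Write $m=m_0t^2$, where $t\in K_S^{\times3}$ and $m_0$ runs through a finite set of representatives of $K_S^\times/K_S^{\times6}$. The algebra $L_S$ depends only on $m_0$. By (\ref{Gamma}) and the change of the self-dual measure, $\Gamma_S^L$ is $|t|_S^{-1/3}$ times an operator depending only on $m_0$. Hence, up to a factor of absolute value one, the map
$$
\xi_{m_0}(\eta)=12^{-1/2}A_K^S\,\mathbf{N}(m)^{1/12}\,y[\eta]
$$
depends only on $m_0$. By Proposition~\ref{inj} it maps $V_S$ onto $V_S^{T,+}$.

The image of $\Sel_S(m)$ in the finite group $T(K_S)/T(K_S)^3$ is isotropic, by the product formula. Let $\Pi$ be the orthogonal projector onto its invariants in $V_S^T$. Theorem~\ref{exact} reads
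\begin{equation}\label{final}
|\tau(m,\eta)|^2=\#\Sel_S(m)\cdot\|\Pi\,\xi_{m_0}(\eta)\|^2 .
\end{equation}
There are finitely many possibilities for the pair $(m_0,\Pi)$.

The projector $\Pi$ does not vanish on $V_S^{T,+}$. Indeed, let $P_2,P_3$ be the involutions at the two finite places of $S$. For each $x$, the trace of $\pi_T(x)$ times any of $1,P_2,P_3$ is nonnegative, and its trace against $P_2P_3$ is $1$. So $\tr\big(\Pi(1+P_2)(1+P_3)\big)\ge1$. It follows that $\sum_j\|\Pi\,\xi_{m_0}(\eta_j)\|^2$ lies between two positive constants.

It remains to compare $\#\Sel_S(m)$ with $h_3(m)$. Consider the classes in $L^\times/L^{\times3}$ whose valuations outside $S$ are divisible by $3$. They form an extension of the $3$-torsion of the $S$-class group of $L$ by the $S$-units modulo cubes. The latter group has bounded order. The $3$-ranks of the class group and of the $S$-class group differ by a bounded amount. The Galois invariant part is the corresponding group for $K$, and the anti-invariant part is $\Sel_S(m)$. So $\#\Sel_S(m)/h_3(m)$ is a power of $3$ with bounded exponent. Both claims now follow from (\ref{final}). \qed

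\ssec{Proof of Corollary~\ref{B}} Part i) follows from Theorem~\ref{A}, since $|\on{disc}L|\asymp\mathbf{N}(m)$. For rational $m$ the field $L$ is biquadratic, so
$$
h_3(m)=\#\Cl(\QQ(\sqrt m))[3]\cdot\#\Cl(\QQ(\sqrt{-3m}))[3].
$$
By Scholz's reflection theorem, the ratio of the two factors lies between $1/3$ and $3$. This gives the first claim of ii). The second follows from the bound $\#\Cl(\QQ(\sqrt m))[3]\ll|m|^{1/3+\epsilon}$ of \cite{EV}, since $\mathbf{N}(m)\asymp m^2$. \qed

\end{document}
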